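\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newcommand{\Sd}{{\mathbb S^2}}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Caps maximize the first Neumann eigenvalue just past the hemisphere]
{Spherical caps maximize the first Neumann eigenvalue just past the hemisphere, and not much further}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the geodesic disk uniquely maximizes the first positive Neumann eigenvalue among all domains in $\Sd$ of the same area, provided this area is at most $2\pi$, or only slightly larger. No condition is imposed on the topology or position of the domain. We also prove that the disk fails to maximize for every area from $58\%$ of the sphere upward. Rigorous counterexamples were previously known from about $80\%$.
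\end{abstract}
\maketitle

\section{Introduction}
The first positive Neumann eigenvalue of a Lipschitz domain $\Om\subset\Sd$ is
\[
\mu_1(\Om)=\min_{u\in H^1(\Om)\text{ nonconstant}}\frac{\int_\Om|\nabla u|^2}{\Var_\Om u},
\qquad\text{where}\quad \Var_\Om u=\min_{k}\int_\Om|u-k|^2 .
\]
Let $B_\theta$ be the cap of aperture $\theta\in(0,\pi)$ about the north pole. We ask for which $\theta$ one has
\begin{equation}\label{main}
\mu_1(\Om)\le\mu_1(B_\theta)\qquad\text{whenever }|\Om|=|B_\theta| .
\end{equation}

Earlier proofs of \eqref{main} restrict either the position or the topology of $\Om$. Adapting Weinberger's Euclidean argument \cite{W}, Ashbaugh and Benguria \cite{AB} treated domains lying in a hemisphere. Bucur, Martinet and Nahon \cite{BMN} needed only that $\Om$ avoid a cap of area $|\Om|<2\pi$. For simply connected domains, \eqref{main} is due to Bandle \cite{Ba} up to half the area of the sphere, to Langford and Laugesen \cite{LL} up to $94\%$, and to Provenzano and Savo \cite{PS} for all areas.

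Bucur, Laugesen, Martinet and Nahon \cite[Theorem 1]{BLMN} showed that some restriction is needed. Their perforated caps violate \eqref{main} from an aperture near $0.7\pi$ onward, that is, from about $80\%$ of the sphere. They also gave numerical and heuristic evidence that ``helmets'', made of a cap and two thin straps, violate it from about $0.61\pi$, or $67\%$. Annular counterexamples of area near $4\pi$ appear in \cite{PS}, and higher dimensional ones in \cite{HLWZ}.

Whether \eqref{main} holds without restriction when $|\Om|\le2\pi$ was raised in \cite{LL}. It is the first open problem of \cite{BLMN}, and is still listed as open in \cite{HLWZ}. We answer it on $\Sd$, and show that the hemisphere is not where maximality stops.

\begin{theorem}\label{thm1}
There is $\delta>0$ such that, for $0<\theta<\frac\pi2+\delta$, every Lipschitz domain $\Om\subset\Sd$ with $|\Om|=|B_\theta|$ satisfies $\mu_1(\Om)\le\mu_1(B_\theta)$. Equality holds only if $\Om$ is a cap.
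\end{theorem}

Maximality does stop soon afterwards.

\begin{theorem}\label{thm2}
If $0.58\,|\Sd|\le|B_\theta|<|\Sd|$, then there is a Lipschitz domain $\Om\subset\Sd$ with $|\Om|=|B_\theta|$ and $\mu_1(\Om)>\mu_1(B_\theta)$.
\end{theorem}

The area $0.58\,|\Sd|$ corresponds to $\cos\theta=-0.16$, or $\theta\approx0.551\pi$.

The computations in \cite{BMN,M} indicate that Theorem \ref{thm1} is false for densities with values in $[0,1]$, so a proof must use that $\Om$ is a set. We add to a trial map of Weinberger type the gradient of the potential of $\one_\Om-\one_{B_\theta}$. This lowers the energy by $\int(\one_\Om-\one_{B_\theta})^2$, which for a set is the area of the symmetric difference. The device comes from the Hashin--Shtrikman bounds for composite materials \cite{HS}. For Theorem \ref{thm2} we take the helmets of \cite[Section 5]{BLMN}, let their straps taper, and prove a rigorous lower bound for the eigenvalue.

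\subsection*{Open problems}
\begin{itemize}
\item We do not locate the transition between the two theorems, and our $\delta$ is not explicit. Do the areas for which \eqref{main} holds form an interval, and where does it end?
\item Does Theorem \ref{thm1} hold on $\mathbb S^n$ for $n\ge3$?
\end{itemize}

\subsection*{Overview}
Section \ref{s:cap} collects facts about caps, and Section \ref{s:trial} builds the trial maps. Theorem \ref{thm1} is proved in Section \ref{s:half} for $\theta\le\pi/2$ and in Section \ref{s:beyond} for the remaining apertures. Section \ref{s:helmet} proves Theorem \ref{thm2}. An estimate on angular Fourier modes is deferred to Section \ref{s:modes}.

\section{Structure of the first eigenfunctions of a cap}\label{s:cap}
Identify $\R^3$ with $\mathbb C\times\R$, write $x=(\sin t\,e^{i\phi},z)$ with $z=\cos t$, and let $e=(0,1)$ be the north pole. Put
\[
B=B_\theta,\qquad c=\cos\theta,\qquad s=\sin\theta,\qquad\mu=\mu_1(B).
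\]
We also use the conformal coordinates $(\xi,\phi)$, where $\xi=\log\tan(t/2)$. A dot denotes $\partial_\xi=\sin t\,\partial_t=-(1-z^2)\partial_z$. In Sections \ref{s:cap}--\ref{s:beyond} a prime denotes $\partial_z$.

For every $\theta\in(0,\pi)$, the eigenspace of $\mu$ is spanned by $g(t)\cos\phi$ and $g(t)\sin\phi$, where $g>0$ on $(0,\theta]$ and
\begin{equation}\label{ode}
\ddot g=(1-\mu\sin^2t)\,g,\qquad \dot g=0\ \text{ at }t=\theta;
\end{equation}
see \cite[Proposition 4.1]{LL}. Normalize by $g(\theta)=s$ and define
\[
U=(ge^{i\phi},0),\qquad p=\frac g{\sin t},\qquad q=\frac{dg}{dt},\qquad j=zp,\qquad\vartheta=1-\frac qp .
\]
These last four are smooth functions of $z\in[c,1]$, with $p(c)=1$ and $q(c)=0$. Equation \eqref{ode} becomes $(1-z^2)p''-4zp'+(\mu-2)p=0$. Differentiation gives
\begin{equation}\label{ids}
q=zp-(1-z^2)p',\qquad q'+j'=\mu p,\qquad(p+zq)'=\mu zp,\qquad(g^2)'=-2pq .
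\end{equation}

\begin{lemma}\label{cap}
Suppose $c\ge0$. Then on $[c,1]$:

(a) $p\ge1$ and $0<j'\le\mu p/2$. Moreover $\mu s^2\ge2$ and $q\ge\mu(z-c)/2$.

(b) $\vartheta$ increases with $t$, and $(1-z)/2\le\vartheta\le1$.

\noindent If $c<0$ is small, then $\mu=2+O(|c|)$, $\|p-1\|_{C^2}=O(|c|)$, and (b) still holds.
\end{lemma}
\begin{proof}
Let $c\ge0$ and $R=q/p=\dot g/g$. By \eqref{ode}, $\dot R=1-\mu\sin^2t-R^2$, and so
\[
\partial_\xi(g^2\dot R)=-\mu g^2\,\partial_\xi\sin^2t<0 .
\]
Since $g^2\dot R$ vanishes at $t=0$, the function $R$ decreases. It ends at $R(\theta)=0$, so $q\ge0$ and $g$ increases with $t$. The equation for $p$ integrates to
\[
(1-z^2)^2p'(z)=(\mu-2)\int_z^1(1-y^2)p(y)\,dy .
\]
At $z=c$ the left side equals $cs^2$. Hence $\mu\ge2$, $p'\ge0$ and $p\ge1$. In the integral, $z(1-y^2)p(y)\le y\sqrt{1-y^2}\,\sqrt{1-z^2}\,p(z)$ by monotonicity of $g$. Thus $zp'\le(\mu-2)p/3$, and $0<j'\le\mu p/2$. Since $j'(c)=1/s^2$, we get $\mu s^2\ge2$. Also $q'=\mu p-j'\ge\mu/2$. The lower bound in (b) follows from
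\[
\vartheta=(1-z)\bigl(1+(1+z)p'/p\bigr).
\]
Finally, $\mu$ and $p$ depend smoothly on $c$, with $\mu=2$ and $p=1$ at $c=0$. Together with the last formula and $\vartheta(c)=1$, this gives the claims for small $c<0$.
\end{proof}

\section{Trial maps adapted to the domain}\label{s:trial}
Integrals with no stated domain or measure are over $\Sd$ with respect to area. For $\R^3$-valued maps, products of gradients are summed over components. For $h$ of mean zero, set
\[
\|h\|_{-1}^2=\sup_\eta\Bigl(2\int h\cdot\eta-\int|\nabla\eta|^2\Bigr).
\]
Let $\Pi$ be a conformal diffeomorphism of $\Sd$ onto a round sphere in $\R^3$, and let $\Lambda^2=\frac12|\nabla\Pi|^2$.

\begin{lemma}\label{corr}
For each $f\in L^\infty(\Sd)$ there is $V\in H^1(\Sd;\R^3)$ such that
\[
\int\nabla V\cdot\nabla\eta=-\int f\,\nabla\Pi\cdot\nabla\eta\quad\text{for all }\eta\in H^1(\Sd;\R^3),
\qquad\int|\nabla V|^2\ge\int f^2\Lambda^2 .
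\]
If $\Pi$ is a translate of $x$, one may take $V=\nabla u-f_0x$, where $f_0$ is the mean of $f$ and $-\Delta u=f-f_0$.
\end{lemma}
\begin{proof}
By conformal invariance and scaling we may assume $\Pi=x$. Write $\eta=X+\zeta x$ with $X$ tangent, so that $\nabla x\cdot\nabla\eta=\dv X+2\zeta$. The derivative of the $\R^3$-valued map $\nabla u$ in a tangent direction $\tau$ is $\nabla^2u(\tau,\cdot)-(\partial_\tau u)x$. Its gradient therefore pairs with $\nabla\eta$ to give
\[
\int\bigl(\nabla^2u:\nabla X+\nabla u\cdot X+\zeta\Delta u-\nabla u\cdot\nabla\zeta\bigr)=\int\Delta u\,(\dv X+2\zeta).
\]
Here we used $\dv\nabla^2u=\nabla\Delta u+\nabla u$ for smooth $u$, and then density. This proves the identity. Taking $\eta=V$ gives $\int|\nabla V|^2=\int f(f+f_0)\ge\int f^2$.
\end{proof}

\begin{proposition}\label{trial}
Suppose $|\Om|=|B|$, $\mu_1(\Om)\ge\mu$, and $\Pi=U$ on $\partial B$. Let $\Phi$ equal $U$ on $B$ and $\Pi$ elsewhere. Put
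\[
f=\one_\Om-\one_B,\qquad b=\frac1{|\Om|}\int f\Phi,\qquad h=f\Phi-\one_\Om b,
\]
and take $V$ from Lemma \ref{corr}. Then
\begin{equation}\label{master}
\int|f|S+\mu\|h\|_{-1}^2\le|\Om|\,|b|^2-2\int h\cdot V,
\end{equation}
where
\[
\mu S=\begin{cases}2\nabla\Pi\cdot\nabla U-\Lambda^2-1+\mu(s^2-g^2)&\text{in }B,\\
1-\Lambda^2+\mu(|\Pi|^2-s^2)&\text{outside }B.\end{cases}
\]
\end{proposition}
\begin{proof}
Let $\Psi=\Phi+\psi$ with $\psi\in H^1(\Sd;\R^3)$. On the complement of $\Om$, whose indicator is $\one_{B^c}-f$, use $|\nabla\Psi|^2\ge2\nabla\Pi\cdot\nabla\Psi-2\Lambda^2$. Subtracting from $\int|\nabla\Psi|^2$ and using the eigenvalue equation for $U$, we find
\begin{align*}
\int_\Om|\nabla\Psi|^2&\le\int_B|\nabla\Psi|^2+\int_{B^c}|\nabla\psi|^2+2\int f(\nabla\Pi\cdot\nabla\Psi-\Lambda^2)\\
&=\mu\int_B(|U|^2+2U\cdot\psi)+2\int f(\nabla\Pi\cdot\nabla\Phi-\Lambda^2)+\int(|\nabla\psi|^2+2f\,\nabla\Pi\cdot\nabla\psi).
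\end{align*}
Take $\psi=V+\eta$. The last integral equals $\int|\nabla\eta|^2-\int|\nabla V|^2$. Because $f^2=|f|$, this is at most $\int|\nabla\eta|^2-\int|f|\Lambda^2$.

Since $\int_BU=0$, the mean of $\Phi$ over $\Om$ is $b$. Thus $\int h=0$, and
\begin{align*}
\Var_\Om\Psi&\ge\Var_\Om\Phi+2\int_\Om(\Phi-b)\cdot\psi\\
&=\int_B(|U|^2+2U\cdot\psi)+\int f|\Phi|^2-|\Om||b|^2+2\int h\cdot\psi .
\end{align*}
Insert both estimates into $\mu\Var_\Om\Psi\le\int_\Om|\nabla\Psi|^2$. We have $\int f=0$, with $f\le0$ in $B$ and $f\ge0$ outside. Therefore
\[
\mu\int|f|S+2\mu\int h\cdot\eta-\int|\nabla\eta|^2\le\mu|\Om||b|^2-2\mu\int h\cdot V .
\]
Now take the supremum over $\eta$.
\end{proof}

\section{Proof of Theorem \ref{thm1} up to the hemisphere}\label{s:half}
Assume $|\Om|=|B|$ and $\mu_1(\Om)\ge\mu$. We must show that $f=0$ almost everywhere, after a rotation of $\Om$. In Sections \ref{ss:center} and \ref{ss:reduce} we allow $c$ to be slightly negative.

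\subsection{Choice of the pole}\label{ss:center}
Extend $p$ by $1$ on $[-1,c]$, let $\Gamma'=p$, and put $v=p\sin t$. Rotate $\Om$ so that the $C^2$ function $y\mapsto\int_\Om\Gamma(x\cdot y)\,dx$ on $\Sd$ is maximal at $y=e$. Its gradient vanishes there, which is Weinberger's centering condition
\begin{equation}\label{center}
\int_\Om v\,e^{i\phi}=0 .
\end{equation}
Its Laplacian there is nonpositive. Writing $\rho(z)\in[0,1]$ for the average of $\one_\Om$ over $\phi$, this says
\[
\int_{-1}^1\rho k\,dz\ge0,\qquad k=-\bigl((1-z^2)p\bigr)'=\begin{cases}q+j,&z>c,\\2z,&z<c.\end{cases}
\]
On $(c,1)$ the function $k-2z$ has integral zero, initial value $-c$, and derivative $\mu p-2$. If $c\ge0$ it is therefore at least $-c$, and so
\[
\int_c^1\rho\,(k-2z)\,dz=\int_c^1(1-\rho)(2z-k)\,dz\le c(1-c).
\]
If $c<0$ is small, then $k-2z=O(|c|)$. Hence
\begin{equation}\label{moment}
\int_{-1}^1\rho z\,dz\ge-\frac{c(1-c)}2\quad(c\ge0),\qquad\int_{-1}^1\rho z\,dz\ge-C|c|\quad(c<0).
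\end{equation}

\subsection{Reduction to one variable}\label{ss:reduce}
Let $\bar f(z)$ be the average of $f$ over $\phi$, let $\tilde f=f-\bar f$, and define
\[
M(z)=\int_{-1}^z\bar f,\qquad a=\int_{-1}^cM\,dz,\qquad a_+=\int_c^1M\,dz,\qquad\beta=\frac a{1-c}.
\]
The function $M$ increases from $0$ on $[-1,c]$ and decreases to $0$ on $[c,1]$, with $|M'|\le1$. If $a_+=0$, then $f=0$ in $B$, and hence everywhere.

Apply Proposition \ref{trial} with $\Pi=x-ce$. Then $\Phi=(ve^{i\phi},-(c-z)_+)$, and $V=\nabla u$ with $-\Delta u=f$. By \eqref{center} we have $b=-\beta e$, so
\[
|\Om||b|^2=2\pi\beta a,\qquad h=f(\Phi+\beta e)+\beta\one_Be .
\]
Outside $B$ we have $S=2c(c-z)$. Inside, $\mu S=2(p+zq-1)+\mu(s^2-g^2)$, so $S(c)=0$ and $S'=2p(z+q)$ by \eqref{ids}. Integration by parts gives
\[
\frac1{2\pi}\int|f|S=2ca+2\int_c^1(j+pq)M\,dz .
\]

For a Lipschitz function $\chi(z)$, integration by parts in $(\xi,\phi)$ gives the Rellich identity
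\begin{equation}\label{rellich}
-2\int f\chi\,\dot u=\iint(1-z^2)\chi'\,(\dot u^2-u_\phi^2)\,d\xi\,d\phi .
\end{equation}
Now $e\cdot\nabla u=-\dot u$, and $\Phi\cdot\nabla u=\chi\dot u$ with $\chi=j$ in $B$ and $\chi=c$ outside. The average of $\dot u$ over $\phi$ is $M$. Writing $-\Delta\tilde u=\tilde f$, we obtain
\[
-\frac1{\pi}\int h\cdot V=2\beta a_++\int_c^1j'M^2\,dz+E,\qquad
E=\frac1{2\pi}\iint_B(1-z^2)j'\,(\tilde u_\xi^2-\tilde u_\phi^2)\,d\xi\,d\phi .
\]
Also $\int_c^1j'M^2=2\int_c^1(j-c)M|M'|\le2\int_c^1(j-c)M$.

Split $h$ into $\bar h=\bar f\Phi+\beta\rho e$ and $\tilde h=\tilde f(\Phi+\beta e)$. These are orthogonal for $\|\cdot\|_{-1}$, since $\bar h$ is the average of $h$ under simultaneous rotations of domain and target about $e$. Set
\[
P=2\int_c^1pqM\,dz,\qquad\bar G=\frac\mu{2\pi}\|\bar h\|_{-1}^2,\qquad\tilde G=\frac\mu{2\pi}\|\tilde h\|_{-1}^2 .
\]
Inequality \eqref{master} now yields
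\begin{equation}\label{key}
P+\bar G+2c(a+a_+)+(\tilde G-E)\le\beta(a+2a_+).
\end{equation}

The next lemma, proved in Section \ref{s:modes}, disposes of the angular dependence.

\begin{lemma}\label{modes}
If $c\ge0$, then $E\le\tilde G$. If $c<0$ is small, then $E\le(1+C|c|)\tilde G$.
\end{lemma}

To bound $\bar G$ we test each component of $\bar h$. Let $M_p(z)=\int_{-1}^zp\bar f$. For smooth $Z(z)$ with $Z(\pm1)=0$, the map $(Ze^{i\phi}/\sin t,0)$ has energy $2\pi\int Z'^2dz$, and its pairing with $\bar h$ is $-2\pi\int M_pZ'\,dz$. Here $Z'$ is an arbitrary smooth function of mean zero. The map $ze$ has energy $8\pi/3$ and pairing $2\pi H$, where
\[
H=\int_{-1}^c(c-2z)M\,dz+\beta\int_{-1}^1\rho z\,dz .
\]
Optimizing over $Z$ and over multiples of $ze$ gives
\begin{equation}\label{Gbar}
\bar G\ge\mu\Bigl(\Var_{[-1,1]}M_p+\tfrac34H^2\Bigr).
\end{equation}

\subsection{The one-dimensional inequality}\label{ss:1d}
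Now let $c\ge0$. For $y\in[0,1]$ put $\hat M(y)=M(c+(1-c)y)/(1-c)$, and define
\[
\alpha=\int_0^1\hat M=\frac{a_+}{(1-c)^2},\qquad\hat\beta=\frac\beta{1+c},\qquad T=\beta+(1-c)\alpha=\frac{a+a_+}{1-c}.
\]
Since $\int\rho z\,dz=s^2/2-a-a_+$, inequality \eqref{moment} says $T\le\frac12+c$. Thus $\beta^2+2(1-c)\alpha\beta\le T^2\le(\frac12+c)T$. Dividing \eqref{key} by $1-c$ and using Lemma \ref{modes}, we find
\begin{equation}\label{upper}
\frac{P+\bar G}{1-c}\le\beta^2+2(1-c)\alpha\beta-2cT\le\varkappa\bigl(\beta^2+2(1-c)\alpha\beta\bigr),\qquad\varkappa=\frac{1-2c}{1+2c}.
\end{equation}
If $c\ge\frac12$, then $P=0$, so $a_+=0$ and we are done. Assume $0\le c<\frac12$. We bound $P+\bar G$ from below in terms of
\[
F=2\int_0^1y\hat M\,dy+2\Var_{[0,1]}\hat M .
\]

First, Lemma \ref{cap} gives $P\ge\mu(1-c)^3\int_0^1y\hat M\,dy$.

Next, $M_p=M$ on $[-1,c]$, where its mean is $(1-c)\hat\beta$. On $[c,1]$ we have $M_p'\le M'\le0$. So on that interval $M_p$ has mean at most $(1-c)\alpha$, and variance at least that of $M$. Splitting the variance between the two intervals gives
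\[
\Var_{[-1,1]}M_p\ge\Var_{[-1,c]}M+(1-c)^3\Var_{[0,1]}\hat M+\frac{s^2}2(1-c)^2(\hat\beta-\alpha)_+^2 .
\]

Finally, on $[-1,c]$ the function $c-2z$ has mean $1$, and $\Var_{[-1,c]}(c-2z)=(1+c)^3/3$. By \eqref{moment} and two applications of Cauchy--Schwarz,
\[
\Bigl(1-\frac c2\Bigr)a\le H+\Bigl(\frac{(1+c)^3}3\Var_{[-1,c]}M\Bigr)^{1/2}
\le\Bigl(\frac{4+(1+c)^3}3\Bigr)^{1/2}\Bigl(\tfrac34H^2+\Var_{[-1,c]}M\Bigr)^{1/2}.
\]
Combining these three estimates with \eqref{Gbar} and $\mu\ge2/s^2$, we obtain
\begin{equation}\label{lower}
\frac{P+\bar G}{1-c}\ge\frac{1-c}{1+c}F+(1-c)(\hat\beta-\alpha)_+^2+K\beta^2,\qquad K=\frac{6(1-c/2)^2}{(1+c)(4+(1+c)^3)}.
\end{equation}

Note that $(1-2c)(1+c)^2\le1$. Hence $(1-2c)(4+(1+c)^3)\le5-7c\le6(1-c/2)^2$, and so $K\ge\varkappa$. Comparing \eqref{upper} with \eqref{lower} therefore gives
\begin{equation}\label{last}
F+(\hat\beta-\alpha)_+^2\le2\varkappa(1+c)^2\alpha\hat\beta\le\frac{2\alpha\hat\beta}{1+2c}.
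\end{equation}
Let $w=\Var_{[0,1]}\hat M$ and $r=\min(1,4\alpha)$. Since $2\int_0^1y\hat M\,dy\ge\alpha-\sqrt{w/3}$,
\begin{equation}\label{F}
F\ge r\bigl(\alpha-\sqrt{w/3}\bigr)+2w\ge r\alpha-\frac{r^2}{24}\ge\frac{10}3\,\alpha\min\bigl(\alpha,\tfrac14\bigr).
\end{equation}
On the other hand,
\begin{equation}\label{elem}
\frac{2\alpha\hat\beta}{1+2c}\le3\alpha\min\bigl(\alpha,\tfrac14\bigr)+(\hat\beta-\alpha)_+^2 .
\end{equation}
Indeed, if $\alpha\le\frac14$, use $2\alpha\hat\beta\le3\alpha^2+(\hat\beta-\alpha)_+^2$. This is clear for $\hat\beta\le\alpha$, and otherwise reads $(\hat\beta-2\alpha)^2\ge0$. If $\alpha>\frac14$, then $T\le\frac12+c$ gives $\hat\beta\le(1+4c)/4$, whence $2\hat\beta/(1+2c)\le\frac34$.

Inequalities \eqref{last}--\eqref{elem} give $F\le\frac9{10}F$. So $F=0$, $\alpha=0$ and $f=0$. This proves Theorem \ref{thm1} for $\theta\le\pi/2$. \qed

\section{Proof of Theorem \ref{thm1} beyond the hemisphere}\label{s:beyond}
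Let $c<0$ be small, and keep the assumptions and notation of Section \ref{s:half}. Constants $C$ do not depend on $c$ or $\Om$. Put
\[
I=a+a_+=\frac1{2\pi}\int|f||z-c|,\qquad J=\frac1{4\pi}\int_B|f|(z-c)^2=\int_c^1(z-c)M\,dz,
\]
and $N=\|f\|_{-1}=\|\nabla u\|_2$. We will prove $N^2\le C|c|I$ and then $I\le CN^2$. For small $|c|$ these force $I=0$, which finishes the proof.

\subsection*{First estimate}
The quantities $\alpha$, $\beta$ and $\int M^2dz$ are at most $CI$, and $I\le C$. By Lemma \ref{cap} and \eqref{moment},
\begin{gather*}
\mu=2+O(|c|),\qquad pq=(1+O(|c|))(z-c),\\
\|M_p-M\|_{L^2}\le C|c|\,\|M\|_{L^2},\qquad\int\rho z\,dz\ge-C|c| .
\end{gather*}
The third bound uses $M_p=pM-\int_c^zp'M$ on $[c,1]$. With these four inputs, the derivation of \eqref{lower} from \eqref{Gbar} gives
\[
P+\bar G\ge F+(\beta-\alpha)_+^2+\tfrac65\beta^2-C|c|I .
\]
Since $\alpha+\beta\le\frac12+C|c|$, we have $2\beta\le\frac34$ when $\alpha>\frac14$. So \eqref{F} and the proof of \eqref{elem} give
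\[
\beta^2+2\alpha\beta\le\tfrac9{10}F+(\beta-\alpha)_+^2+\beta^2\le\tfrac{11}{12}\bigl(F+(\beta-\alpha)_+^2+\tfrac65\beta^2\bigr).
\]
The left side is $\beta(a+2a_+)+O(|c|I)$. Thus \eqref{key} implies
\[
\tfrac1{12}(P+\bar G)+\tilde G-E\le C|c|I .
\]
We have $\tilde G\le CN^2$, because $\Phi+\beta e$ is bounded in $W^{1,\infty}$. Lemma \ref{modes} then yields
\[
J+\beta^2+\bar G\le C|c|(I+N^2),\qquad\tilde G\le E+C|c|(I+N^2).
\]
Apply \eqref{rellich} to $\tilde u$ with $\chi=(j-c)\one_B=O((z-c)_+)$. By Cauchy--Schwarz, $|E|\le C\sqrt J\,N$. Furthermore,
\[
(1-cz)f=x\cdot h-\beta z\one_\Om-f\,x\cdot(\Phi-\Pi),\qquad|\Phi-\Pi|\le C(z-c)_+ ,
\]
so $N\le C(\|h\|_{-1}+\beta+\sqrt J)$. Altogether, $N^2\le C|c|(I+N^2)+C\sqrt J\,N$. Using the bound on $J$ and absorbing the terms in $N^2$, we get $N^2\le C|c|I$.

\subsection*{Second estimate}
We apply Proposition \ref{trial} again, with a different $\Pi$. The map
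\[
\Pi_0(x)=\frac{\bigl(\sin t\,e^{i\phi},\,\sqrt3\,z/2\bigr)}{1+z/2}
\]
is conformal onto the sphere of radius $2/\sqrt3$ centered at $-e/\sqrt3$, with $\Lambda=1/(1+z/2)$. Let $\Pi=s\,\Pi_0\circ\gamma$, where $\gamma$ is the translation in $\xi$ that takes $B$ to the upper hemisphere. On $\partial B$ we have $\Pi=U$, $\Lambda=1$ and $\nabla\Pi\cdot\nabla U=1$. So $S$ vanishes on $\partial B$ from both sides. At $c=0$ one computes
\[
2S=\bigl(z+\tfrac74z^2\bigr)\Lambda^2+2z^2\quad(z>0),\qquad2S=(\Lambda-1)(3-\Lambda)\quad(z<0),
\]
and therefore $S\ge|z|/5$. On each side $S$ is smooth in $(z,c)$, so $S\ge|z-c|/10$ for small $|c|$. The left side of \eqref{master} is thus at least $I/C$.

It remains to see that the right side is at most $CN^2$. Since $\Phi$ is uniformly Lipschitz, $|b|\le CN$. Transfer $f$ to the sphere $\Pi(\Sd)$ and rescale that sphere to unit size. There $V$ is a bounded multiple of $\nabla u_*-f_0x$, where $-\Delta u_*=f-f_0$. The change of variables is uniformly smooth, so $|f_0|+\|\nabla u_*\|_2\le CN$. Hence $|\int_\Om b\cdot V|\le CN^2$. The remaining term $\int f\Phi\cdot V$ becomes $\int fW\cdot(\nabla u_*-f_0x)$, with $W$ uniformly Lipschitz. Write $X$ for the tangential part of $W$. Up to terms of size $O(N^2)$ containing $f_0$, this integral equals
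\[
-\int\Delta u_*\,X\cdot\nabla u_*=\int\Bigl(\nabla X(\nabla u_*,\nabla u_*)-\tfrac12|\nabla u_*|^2\dv X\Bigr)=O(N^2).
\]
Thus $I\le CN^2$, and Theorem \ref{thm1} is proved. \qed

\section{Tapered helmets and the proof of Theorem \ref{thm2}}\label{s:helmet}
Let $\theta>\pi/2$, and put $\ell=\pi-\theta$ and $\lambda=\mu-1/s^2$. Primes now denote derivatives in a variable $\tau$. For a smooth, even, positive function $\omega(\tau)$, define
\[
Q(v)=\int_0^\ell\omega\,(v'^2-\mu v^2)\,d\tau,\qquad\mathcal E=\inf\{Q(v):v(0)=0,\ v(\ell)=1\}.
\]

\begin{proposition}\label{helmet}
Suppose that

(i) $Q(v)>0$ for every nonzero $v\in H^1(0,\ell)$ with $v(\ell)=0$, and

(ii) $\mathcal E+\lambda\int_0^\ell\omega>0$.

\noindent Then some Lipschitz domain of area $|B|$ has first eigenvalue greater than $\mu$.
\end{proposition}

For $\omega=1$, these are the conditions derived heuristically in \cite[Section 5]{BLMN} from the dumbbell asymptotics of Arrieta \cite{Ar}.

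\begin{proof}
Fix $\ell_1\in(\ell,\pi/2)$ and define the strap
\[
T_1=\{(\cos y\sin\tau,\ \sin y,\ -\cos y\cos\tau):|\tau|<\ell_1,\ |y|<\e\omega(\tau)\}.
\]
The metric in these coordinates is $\cos^2y\,d\tau^2+dy^2$. Let $T_2$ be the rotation of $T_1$ by $\pi/2$ about $e$. Set $\Om^\e=B^\e\cup T_1\cup T_2$, where the aperture $\theta_\e$ of the cap $B^\e$ is chosen so that $|\Om^\e|=|B|$. For small $\e$ this is a Lipschitz domain, and
\[
\theta_\e=\theta-\frac{4\e}{\pi s}\int_0^\ell\omega+o(\e).
\]
Hadamard's formula $d\mu/d\theta=-\lambda s^3/\int_0^\theta g^2\sin t\,dt$ gives
\begin{equation}\label{hadamard}
\mu_1(B^\e)-\mu=\frac{4\e\lambda s^2\int_0^\ell\omega}{\pi\int_0^\theta g^2\sin t\,dt}+o(\e).
\end{equation}

Suppose that $\mu_1(\Om^\e)\le\mu$ along a sequence $\e\to0$. Let $D=\Om^\e\setminus B^\e$, and take a first eigenfunction $u$ normalized by $\int_{B^\e}u^2+\e^{-1}\int_Du^2=1$. On $B^\e$ write $u=u_0+u_1+u_2$, where $u_0$ is constant, $u_1$ lies in the first positive eigenspace of $B^\e$, and $u_2$ is orthogonal to both. Since $u$ has mean zero, $u_0=O(\e)$. The spectral gap of the cap gives $c_0>0$, independent of $\e$, such that
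\begin{equation}\label{split}
0\ge O(\e^2)+(\mu_1(B^\e)-\mu)\int_{B^\e}u_1^2+c_0\|u_2\|_{H^1(B^\e)}^2+\int_D(|\nabla u|^2-\mu u^2).
\end{equation}
Hence $\|u_2\|_{H^1}^2=O(\e)$, and $\int_{T_i}(|\nabla u|^2+u^2)=O(\e)$ for $i=1,2$.

On each strap, the rescaled function $u(\tau,\e\omega(\tau)Y)$ is therefore bounded in $H^1$ of the rectangle $(-\ell_1,\ell_1)\times(-1,1)$, and its $Y$-derivative is $O(\e)$ in $L^2$. Along a subsequence it converges, weakly in $H^1$ and strongly in $L^2$, to a function $v_i(\tau)$. We may also assume that $u_1\to g(t)(A_1\cos\phi+A_2\sin\phi)$.

By the Sobolev inequality,
\[
\e^{-1}\int_{T_i\cap B^\e}u_2^2\le C\e^{-1/2}\|u_2\|_{L^4}^2\to0 .
\]
So $v_i$ agrees with the limit of $u_1$ for $|\tau|>\ell$, and $v_i(\pm\ell)=\pm sA_i$. Let $v_i^{\rm o}$ and $v_i^{\rm e}$ be the odd and even parts of $v_i$. Then $v_i^{\rm e}(\ell)=0$ and $v_i^{\rm o}(\ell)=sA_i$.

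Over a compact subset of $\{0<|\tau|<\ell\}$, the straps are eventually disjoint from each other and from $B^\e$. Divide \eqref{split} by $\e$. Using \eqref{hadamard}, lower semicontinuity on such subsets, and strong $L^2$ convergence, we obtain
\[
0\ge4\sum_{i=1}^2\Bigl(\lambda s^2A_i^2\int_0^\ell\omega+Q(v_i^{\rm o})+Q(v_i^{\rm e})\Bigr).
\]
Since $Q(v_i^{\rm o})\ge s^2A_i^2\mathcal E$, conditions (i) and (ii) force $A_i=0$, and then $v_i=0$ on $(-\ell,\ell)$. This contradicts the normalization of $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $c\le-0.16$. Take $\omega=\cosh^2\gamma\tau$, where $\gamma\ge0$ is such that $k=\sqrt{\mu-\gamma^2}$ satisfies $0<k\ell<\pi/2$. With $y=v\cosh\gamma\tau$, integration by parts gives
\[
Q(v)=\int_0^\ell(y'^2-k^2y^2)\,d\tau-\gamma\tanh(\gamma\ell)\,y(\ell)^2 .
\]
So (i) holds, and $\mathcal E=\cosh^2(\gamma\ell)\,(k\cot k\ell-\gamma\tanh\gamma\ell)$. We check (ii) in two cases.

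\emph{Case $\mu\ell^2<\pi^2/4$.} Take $\gamma=0$ and $\kappa=\ell\sqrt\mu$. Condition (ii) reads $\kappa\cot\kappa+\kappa^2>\ell^2/\sin^2\ell$. Integrating \eqref{ode} in $\xi$ shows $\mu>1$, so $\kappa>\ell$. The left side is concave in $\kappa^2$ and the right side is convex in $\ell^2$. Both equal $1$ at $0$ and $\pi^2/4$ at $\pi/2$. Hence
\[
\kappa\cot\kappa+\kappa^2\ge1+(1-4/\pi^2)\kappa^2>1+(1-4/\pi^2)\ell^2\ge\ell^2/\sin^2\ell .
\]

\emph{Case $\mu\ell^2\ge\pi^2/4$.} Put $X=\sqrt{\mu\ell^2-\pi^2/4}$. As $\gamma$ decreases to $X/\ell$, the quantity $\ell^2(\lambda+\mathcal E/\int_0^\ell\omega)$ tends to
\begin{equation}\label{crit}
\frac{\pi^2}4-X^2\,\frac{\sinh2X-2X}{\sinh2X+2X}-\frac{\ell^2}{\sin^2\ell},
\end{equation}
where the middle term is $0$ if $X=0$. It suffices to show that \eqref{crit} is positive. It decreases in both $X$ and $\ell$. The trial function $\sin t\cos\phi$ on $B$ gives
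\[
\mu\le2-\frac{|c|(1-c^2)}{2/3+|c|}.
\]
The fraction increases for $0.16\le|c|\le0.25$. In that range $\mu<1.8115$ and $\ell<\pi/2-0.16<1.4108$. For $|c|\ge0.25$ we have $\mu<2$ and $\ell<1.321$. In both ranges $\mu\ell^2<3.61$, so $X<1.07$. Since $\sinh2.14<4.2$, the middle term of \eqref{crit} is smaller than $0.373$ in absolute value. Also $\ell^2/\sin^2\ell<1.4108^2/0.9744<2.043$. Thus \eqref{crit} exceeds $2.467-0.373-2.043>0$.
\end{proof}

\section{Proof of Lemma \ref{modes}}\label{s:modes}
Expand $f\sin^2t=\sum f_n(\xi)e^{in\phi}$ and $u=\sum u_n(\xi)e^{in\phi}$. Then $n^2u_n-\ddot u_n=f_n$ and $f_n=O(e^{-2|\xi|})$. For $n\ge1$, the functions $A_\pm=nu_n\pm\dot u_n$ satisfy $(n\mp\partial_\xi)A_\pm=f_n$, so that
\[
A_+(\xi)=\int_\xi^\infty e^{-n(r-\xi)}f_n(r)\,dr,\qquad A_-(\xi)=\int_{-\infty}^\xi e^{-n(\xi-r)}f_n(r)\,dr .
\]
Define also
\[
Y_+(\xi)=\int_\xi^\infty e^{-(n+1)(r-\xi)}(vf_n)(r)\,dr,\qquad Y_-(\xi)=\int_{-\infty}^\xi e^{-(n-1)(\xi-r)}(vf_n)(r)\,dr .
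\]
For $n=1$, condition \eqref{center} says that $\int_\R vf_1=0$, so $Y_-$ decays at both ends. In this section all integrals are with respect to $\xi$, and $B$ stands for the half-line $\{t<\theta\}$.

The horizontal part of $\tilde h$ is $\tilde fve^{i\phi}$. The modes $n$ and $-n$ of $f$ contribute to it the angular frequencies $n+1$ and $-(n-1)$. By Plancherel's theorem,
\[
\tilde G\ge\mu\sum_{n\ge1}\int_\R(|Y_+|^2+|Y_-|^2),\qquad E=-2\sum_{n\ge1}\int_B\frac{j'}{p^2}\,v^2\operatorname{Re}(A_+\overline{A_-}).
\]
By Lemma \ref{cap}, $0<j'/p^2\le\mu/2$ if $c\ge0$, and $0<j'/p^2\le(1+C|c|)\mu/2$ if $c<0$ is small. Since $|A_+A_-|\le|A_-|^2+\frac14|A_+|^2$, it suffices to prove, for each $n\ge1$, that
\begin{equation}\label{two}
\int_B|vA_-|^2\le\int_B|Y_-|^2,\qquad\int_B|vA_+|^2\le4\int_\R|Y_+|^2+4\int_{\R\setminus B}|Y_-|^2 .
\end{equation}
Extend $\vartheta$ to $\R$ by $\vartheta=1-\dot v/v$. Outside $B$ it equals $1-z\in[0,2]$.

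\subsection*{The first inequality in \eqref{two}}
The function $Z=Y_--vA_-$ satisfies $(n-1)Z+\dot Z=\vartheta vA_-$. Therefore
\[
|Y_-|^2-|vA_-|^2\ge2\operatorname{Re}(vA_-\overline Z)\ge\frac{\partial_\xi|Z|^2}\vartheta .
\]
As $\xi\to-\infty$ we have $Z=O(e^{3\xi})$ and $1/\vartheta=O(e^{-2\xi})$. Integrate by parts over $B$. The right side has nonnegative integral, because $\vartheta$ increases there.

\subsection*{The second inequality in \eqref{two}}
Put $y=vA_+$, and now let $Z=y-Y_+$. Then $\dot Z=(n+1)Z-\vartheta y$, and $Z$ vanishes at $\pm\infty$. We compute
\[
4|Y_+|^2-\one_B|y|^2+2\partial_\xi|Z|^2=(4-\one_B)|y|^2-4(2+\vartheta)\operatorname{Re}(y\overline Z)+4(n+2)|Z|^2 .
\]
The right side is nonnegative when $(2+\vartheta)^2\le(4-\one_B)(n+2)$. This holds in $B$ for all $n\ge1$, since $\vartheta\le1$ there. It holds outside $B$ for $n\ge2$, since $\vartheta\le2$.

It remains to treat $n=1$ outside $B$. There $v\cosh\xi=1$ and $Y_-=-\int_\xi^\infty vf_1$. Substituting $f_1=vf_1\cosh\xi$ into the formula for $A_+$ gives
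\[
y=\frac{1+z}2\,Y_+-\frac{1-z}2\,Y_- .
\]
Hence $|y|^2\le|Y_+|^2+|Y_-|^2$, and
\[
4|Y_+|^2+4|Y_-|^2+2\partial_\xi|Z|^2\ge4|y|^2-8|y||Z|+8|Z|^2\ge0 .
\]
In every case, integration over $\R$ gives the second inequality in \eqref{two}. \qed

\end{document}
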